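\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FL}{\mathcal FL}
\newcommand{\LL}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ft}{\widehat}

\begin{document}

\title[Sharp unconditional uniqueness for the cubic NLS]
{Sharp unconditional uniqueness for the cubic nonlinear Schr\"odinger equation on 2-$d$ and 3-$d$ tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
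We consider the cubic nonlinear Schr\"odinger equation on rectangular tori, with elliptic or hyperbolic dispersion. In the elliptic case, we prove that solutions are unique in $C([0,T];H^{1/3}(\T^2))$ and in $C([0,T];H^{1/2}(\T^3))$. The nonlinearity is not defined below these exponents, and the second one is also scaling critical. This settles the two dimensions in which Kato's uniqueness problem for the periodic cubic equation was open. The method also gives uniqueness in every Fourier--Lebesgue space on $\T^2$ of positive regularity that embeds in $L^3$, for the hyperbolic equation on $\T^3$ in its whole well-posedness range $s>\frac12$, and in the critical space $H^{1/2}(\R^3)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Cubic Schr\"odinger equations on tori}

This paper concerns the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
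i\partial_tu+\LL u=F(u),\qquad F(u)=\pm|u|^2u,\qquad
\LL=\sum_{j=1}^d\theta_j\partial_{x_j}^2,
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$, where $\theta_j\in\R\setminus\{0\}$. After a dilation of the coordinates, this covers all rectangular tori, rational or not. We call \eqref{NLS} \emph{elliptic} if all $\theta_j$ are positive, and \emph{hyperbolic} if both signs occur. The sign of the nonlinearity plays no role. The Fourier--Lebesgue space $\FL^{s,p}(\T^d)$ has the norm $\|\langle n\rangle^s\ft f(n)\|_{\ell^p}$, so that $\FL^{s,2}=H^s$.

The local existence theory is well developed. The elliptic equation is locally well-posed in $H^s(\T^2)$ for $s>0$ \cite{B93,BD15}, and in $H^s(\T^3)$ down to the scaling-critical exponent $s=\frac12$ \cite{Lee}. On the standard tori $\T^2$ and $\T^3$, the hyperbolic equation is locally well-posed for $s>\frac12$ \cite{Wang,LZ} and exhibits norm inflation at $s=\frac12$ \cite{SW}. Liang, Shen, and Wang \cite{LSW} showed that the two-dimensional hyperbolic threshold drops to $s>0$ on certain irrational tori. In all these results, uniqueness is obtained within an auxiliary space.

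\subsection{Unconditional uniqueness}

Following Kato \cite{Kato}, one says that \emph{unconditional uniqueness} holds in a space $B$ if two solutions in $C([0,T];B)$ with the same initial value coincide. For $F(u)$ to be a distribution one needs $B\subset L^3$, which for $B=H^s(\T^d)$ means $s\ge\frac d6$. Taking scaling into account as well, the best range one can hope for is
\begin{equation}\label{range}
s\ge\max\Big(\frac d6,\ \frac d2-1\Big).
\end{equation}

For the elliptic equation, \eqref{range} was reached in $d=1$ by Guo, Kwon, and Oh \cite{GKO}, using normal forms. It was reached in $d\ge4$ by Chen and Holmer \cite{CH} and by Chen, Shen, and Zhang \cite{CSZ}, using the Gross--Pitaevskii hierarchy. For $d=2,3$, after the work of Herr and Sohinger \cite{HS}, the best results known to us are those of Kishimoto \cite{Kishi}:
\[
s>\tfrac25\ \text{ on }\T^2,\qquad s>\tfrac34\ \text{ on }\T^3.
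\]
The starting point of the present work is the paper \cite{BOW} of Ba\c{s}ako\u{g}lu, Oh, and Wang. They treated both the hyperbolic and the elliptic equation on the standard $\T^2$, in $\FL^{s,p}$ with $s>\max(1-\frac1p,\frac43-\frac2p)$. For the elliptic equation, this reaches the $L^3$-threshold when $p\ge3$, but not in the Sobolev scale.

Our first theorem closes the two-dimensional gap.

\begin{theorem}\label{THM:1}
Let $d=2$. Suppose that \eqref{NLS} is elliptic, or that $-\theta_1/\theta_2$ is rational but not the square of a rational number. Let $1\le p\le2$ and $\sigma>\max(0,1-\frac3{2p})$. Then two solutions to \eqref{NLS} in
\[
L^\infty\big([0,T];L^3(\T^2)\cap\FL^{\sigma,p}(\T^2)\big)
\]
with the same initial value coincide.
\end{theorem}

\begin{corollary}\label{COR:2}
Let $\theta_1,\theta_2$ be as in Theorem \ref{THM:1}.

\smallskip\noindent\textup{(i)} Unconditional uniqueness holds in $H^s(\T^2)$ for all $s\ge\frac13$.

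\smallskip\noindent\textup{(ii)} More generally, it holds in $\FL^{s,p}(\T^2)$ for all $s>0$ and $1\le p\le\infty$ such that $\FL^{s,p}(\T^2)\subset L^3(\T^2)$.
\end{corollary}

In three dimensions, the two exponents in \eqref{range} both equal $\frac12$, so there is no room either in the scaling or in the definition of the nonlinearity. Our main result covers this endpoint, with no restriction on the size of the solutions.

\begin{theorem}\label{THM:3}
Let $d=3$.

\smallskip\noindent\textup{(i)} If \eqref{NLS} is elliptic, then unconditional uniqueness holds in $H^s(\T^3)$ for all $s\ge\frac12$.

\smallskip\noindent\textup{(ii)} If \eqref{NLS} is hyperbolic, then it holds in $H^s(\T^3)$ for all $s>\frac12$.
\end{theorem}

Together with \cite{GKO,CH,CSZ}, Corollary \ref{COR:2}\,(i) and Theorem \ref{THM:3}\,(i) establish the full range \eqref{range} for the elliptic cubic NLS in every dimension. Combined with the existence results above, they give unconditional local well-posedness in $H^{1/3}(\T^2)$ and $H^{1/2}(\T^3)$. By \cite{HK}, the former is global for the defocusing equation on the standard torus. In view of \cite{SW}, Theorem \ref{THM:3}\,(ii) covers the whole well-posedness range on the standard $\T^3$.

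On $\R^3$, unconditional uniqueness for the elliptic equation is known for $s>\frac12$; see \cite{FT,WT,HF}. To our knowledge the endpoint was open there too. It follows from the first half of our argument.

\begin{theorem}\label{THM:4}
For \eqref{NLS} posed on $\R^3$, elliptic or hyperbolic, unconditional uniqueness holds in $H^{1/2}(\R^3)$.
\end{theorem}

\begin{remark}
Corollary \ref{COR:2}\,(ii) is a uniqueness statement. We do not prove persistence of the $\FL^{s,p}$-norm for $p\ne2$, and we do not treat $s=0$, $p\le\frac32$. Theorem \ref{THM:1} does not apply to the hyperbolic equation on the standard $\T^2$, where estimate \eqref{S2} below fails. For that equation we add nothing to \cite{BOW}, and its global Cauchy problem is not addressed here.
\end{remark}

\subsection{Approach by frequency-dependent time intervals}

We use neither normal forms nor hierarchies. Instead, we show directly that every solution belongs to a space in which uniqueness can be proved by a contraction estimate.

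A wave of frequency $N$ disperses as on $\R^d$ for times up to $N^{-1}$. Cutting time into intervals of this length is an idea of Burq, G\'erard, and Tzvetkov \cite{BGT} and of Koch and Tzvetkov \cite{KTz}. It has been used for uniqueness questions for other equations, for instance in \cite{MP}. In two dimensions, a telescoping version of it is all we need.

In three dimensions, two further difficulties arise. The first is that interactions of high frequencies with a low frequency output diverge logarithmically in the endpoint Strichartz argument of \cite{FT,WT}. We overcome this by a preliminary gain of a power of $N$ (Lemma \ref{LEM:gain}). It comes from a pointwise-in-time inequality for a weighted $B^{-1}_{\infty,\infty}$-norm, which involves the Hardy--Littlewood maximal function. This step is related to the refined Sobolev inequality of G\'erard, Meyer, and Oru \cite{GMO}, and to Meyer's use of a weak critical norm for the Navier--Stokes equations \cite{Meyer}.

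The second difficulty is that, at the critical regularity, nothing is gained in passing from intervals of length $N^{-1}$ to intervals of fixed length. We therefore prove a bound on intervals of length $\lambda/N$, for all $N$ simultaneously, by induction on $\lambda$. Here we use the spaces of Herr, Tataru, and Tzvetkov \cite{HTT} and the scale-invariant Strichartz estimates of Killip and Vi\c{s}an \cite{KV}.

\subsection{Outline of the paper}

Section \ref{SEC:2} collects the linear estimates and function spaces. Section \ref{SEC:3} contains the proofs of Theorem \ref{THM:1} and Corollary \ref{COR:2}. In Section \ref{SEC:4} we study three-dimensional solutions on intervals of length $N^{-1}$, and in Section \ref{SEC:5} we carry out the induction and prove Theorem \ref{THM:3}. Theorem \ref{THM:4} is proved in Appendix \ref{SEC:A}.

\section{Preliminaries}\label{SEC:2}

\subsection{Notations}

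The measure on $\T^d$ is normalized. Implicit constants may depend on $\theta_1,\dots,\theta_d$ and on the fixed exponents. We write $L^q_IL^r=L^q(I;L^r_x)$ and $L^q_I=L^q(I\times\T^d)$. The propagator $S(t)=e^{it\LL}$ has the symbol $e^{-it\omega(n)}$, where $\omega(n)=\sum_j\theta_jn_j^2$.

The letters $K,L,N$ denote dyadic integers $\ge1$, and $Q_N=[-2N,2N]^d$. Fix a smooth even function $0\le\varphi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Let $P_{\le N}$ have the symbol $\prod_j\varphi(n_j/N)$, and set $P_N=P_{\le N}-P_{\le N/2}$, with $P_{\le1/2}=0$. We write
\[
u_N=P_Nu,\qquad u_{\le N}=P_{\le N}u,\qquad u_{>N}=u-u_{\le N}.
\]
A product of three functions with frequencies in $Q_{N/16}$ is annihilated by $P_N$. For a set $E\subset\Z^d$, $P_E$ is the sharp Fourier projection onto $E$.

A \emph{solution} is a function $u\in L^\infty_{[0,T]}L^3$ satisfying \eqref{NLS} in the sense of distributions. Since $F(u)\in L^\infty_{[0,T]}L^1$, we may modify $u$ on a null set of times so that each Fourier coefficient is Lipschitz. Duhamel's formula then holds between any two times. We will often use the identity
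\begin{equation}\label{diff}
F(u)-F(v)=\pm\big((|u|^2+|v|^2)(u-v)+uv\,\overline{(u-v)}\big).
\end{equation}

Given $T\le1$ and $L$, divide $[0,T]$ into $L$ equal intervals, and let $t_L(t)$ be the left endpoint of the one containing $t$. We define the piecewise linear evolution
\begin{equation}\label{vNL}
v_{N,L}(t)=S\big(t-t_L(t)\big)\,u_N\big(t_L(t)\big).
\end{equation}

\subsection{Strichartz estimates}

A pair $(q,r)$ is \emph{admissible} if $\frac2q+\frac dr=\frac d2$, $2\le q\le\infty$, and $r<\infty$. The first lemma is the flat case of the estimates in \cite{BGT}. It does not depend on the signs of the $\theta_j$.

\begin{lemma}\label{LEM:short}
Let $d\in\{2,3\}$.

\smallskip\noindent\textup{(i)} For $|t|\le N^{-1}$, we have
$\|S(t)P_{\le2N}f\|_{L^\infty}\les\min(N^d,|t|^{-d/2})\|f\|_{L^1}$.

\smallskip\noindent\textup{(ii)} Let $I$ be an interval with $|I|\le N^{-1}$ and left endpoint $t_I$. Suppose that $(i\partial_t+\LL)v=G_1+G_2$ on $I$, where $v,G_1,G_2$ have frequencies in $Q_N$. Then, for all admissible pairs $(q,r)$ and $(q_j,r_j)$,
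\[
\|v\|_{L^q_IL^r}\les\|v(t_I)\|_{L^2}+\|G_1\|_{L_I^{q_1'}L^{r_1'}}+\|G_2\|_{L_I^{q_2'}L^{r_2'}}.
\]
\end{lemma}

\begin{proof}
The kernel in (i) is a product of one-dimensional kernels. By Poisson summation, each of these is the periodization of a constant multiple of
$\int\varphi(\xi/2N)e^{i(x\xi-\theta_jt\xi^2)}d\xi$.
This integral is $O(\min(N,|t|^{-1/2}))$. For $|x|$ larger than a constant, it is $O(N^{-1}|x|^{-2})$ by two integrations by parts. This gives (i). Part (ii) is the theorem of Keel and Tao \cite{KT}, applied to $\mathbf 1_I(t)S(t)P_{\le2N}$.
\end{proof}

On a time interval of length one we use the following known estimates. They are stated in the references for cubes centered at the origin, and extend to all cubes by Galilean invariance.

\begin{lemma}\label{LEM:long}
Let $f\in L^2(\T^d)$ have frequencies in a cube of side length $O(L)$, and let $\kappa>0$. Then
\begin{align}
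\|S(t)f\|_{L^4_{[0,1]}}&\les L^{\kappa}\|f\|_{L^2}
&&\text{if $d=2$ and $\theta_1,\theta_2$ are as in Theorem \ref{THM:1}},\label{S2}\\
\|S(t)f\|_{L^p_{[0,1]}}&\les L^{\frac32-\frac5p}\|f\|_{L^2}
&&\text{if $d=3$, $\LL$ is elliptic, and $p>\tfrac{10}3$},\label{S3}\\
\|S(t)f\|_{L^4_{[0,1]}}&\les L^{\frac14+\kappa}\|f\|_{L^2}
&&\text{if $d=3$ and $\LL$ is hyperbolic}.\label{S3h}
\end{align}
\end{lemma}

For \eqref{S2}, see \cite{B93,BD15} in the elliptic case and \cite{LSW} in the hyperbolic case. Estimate \eqref{S3} is proved in \cite{KV}, and \eqref{S3h} in \cite{BD17}.

\subsection{Function spaces}

For a right-continuous function $g$ on a compact interval $I$, set
\[
\|g\|_{V^2(I)}=\sup_I|g|+\sup_{t_0<\dots<t_J}\Big(\sum_{j=1}^J|g(t_j)-g(t_{j-1})|^2\Big)^{1/2}.
\]
Following \cite{HTT}, define
\[
\|u\|_{Y^s(I)}^2=\sum_{n\in\Z^d}\langle n\rangle^{2s}\big\|e^{it\omega(n)}\ft u(t,n)\big\|_{V^2(I)}^2.
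\]
The square of this norm is additive over disjoint sets of frequencies, and bounded Fourier multipliers act boundedly. Moreover, $\|u\|_{L^\infty_IH^s}\le\|u\|_{Y^s(I)}$ and $\|S(t)f\|_{Y^s(I)}=\|f\|_{H^s}$.

\begin{lemma}\label{LEM:Y}
\textup{(i)} If $I$ is divided into finitely many intervals $I_j$, then
$\|u\|^2_{Y^s(I)}\les\sum_j\|u\|^2_{Y^s(I_j)}$, with an absolute constant.

\smallskip\noindent\textup{(ii)} Let $2<q<\infty$. If $\|S(t)P_Ef\|_{L^q_IL^r}\le A\|f\|_{L^2}$ for all $f$, then
$\|P_Eu\|_{L^q_IL^r}\les A\|P_Eu\|_{Y^0(I)}$.

\smallskip\noindent\textup{(iii)} Let $E$ be finite and $G\in L^1_I$. Then
\[
\Big\|P_E\int_{t_I}^tS(t-t')G(t')\,dt'\Big\|_{Y^s(I)}
\les\sup\Big\{\Big|\int_I\int G\,\overline\phi\,dx\,dt\Big|:\ \phi=P_E\phi,\ \|\phi\|_{Y^{-s}(I)}\le1\Big\}.
\]
\end{lemma}

\begin{proof}
For (i), bound an increment joining two different intervals by the suprema over them. Each $I_j$ is used in this way at most twice. Part (ii) follows from the embeddings $Y^0\subset V^2\subset U^q$; see \cite[Section 2]{HTT}. For (iii), let $g_n(t)=\int_{t_I}^te^{it'\omega(n)}\ft G(t',n)\,dt'$, and choose for each $n\in E$ a partition that nearly attains the $2$-variation of $g_n$. Then test against the function $\phi$ for which $e^{it\omega(n)}\ft\phi(t,n)$ equals $\langle n\rangle^{2s}(g_n(t_j)-g_n(t_{j-1}))$ on $[t_{j-1},t_j)$.
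\end{proof}

By (ii), the estimates of Lemma \ref{LEM:long} hold for general functions of space and time, with the $Y^0$-norm on the right. We use this without further comment.

\section{The two-dimensional case}\label{SEC:3}

In this section, the hypotheses of Theorem \ref{THM:1} are in force and $T\le1$. Implicit constants may depend on the norms of the solutions in the class of that theorem.

\subsection{An $L^4$-bound for arbitrary solutions}

\begin{lemma}\label{LEM:L4}
There is $\delta>0$ such that $\|u_N\|_{L^4_{[0,T]}}\les N^{-\delta}$ for every solution $u$ as in Theorem \ref{THM:1}.
\end{lemma}

\begin{proof}
With the notation \eqref{vNL}, write
\[
u_N=v_{N,1}+\sum_{2\le L\le N}(v_{N,L}-v_{N,L/2})+(u_N-v_{N,N}).
\]
By \eqref{S2} and $\ell^p\subset\ell^2$, the first term is $O(N^{\kappa-\sigma})$ in $L^4_{[0,T]}$.

On each of the $L$ intervals of length $T/L$, the function $v_{N,L}-v_{N,L/2}$ is a linear solution. Its initial value has the form
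\[
g=u_N(t')-S(t'-t'')u_N(t''),\qquad 0\le t'-t''\le L^{-1}.
\]
We have $\|\ft g\|_{\ell^p}\les N^{-\sigma}$. Duhamel's formula and $F(u)\in L^\infty_{[0,T]}L^1$ give $\|\ft g\|_{\ell^\infty}\les L^{-1}$. Hence $\|g\|_{L^2}\les N^{-\sigma p/2}L^{p/2-1}$. Applying \eqref{S2} on each interval and summing fourth powers, we get
\[
\|v_{N,L}-v_{N,L/2}\|_{L^4_{[0,T]}}\les N^{\kappa-\frac{\sigma p}2}L^{\frac p2-\frac34}.
\]
The hypothesis on $\sigma$ says that $\frac{\sigma p}2>\max(0,\frac p2-\frac34)$. Thus, for small $\kappa$, the sum over $L\le N$ is bounded by a negative power of $N$.

Finally, let $I$ be one of the $N$ intervals of length $T/N$. By Lemma \ref{LEM:short}\,(ii) with the admissible pairs $(4,4)$ and $(\frac83,8)$, and by Bernstein's inequality,
\[
\|u_N-v_{N,N}\|_{L^4_I}\les\|P_NF(u)\|_{L_I^{8/5}L^{8/7}}\les N^{-\frac58}N^{\frac14}\|F(u)\|_{L^\infty_IL^1}\les N^{-\frac38}.
\]
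Summing fourth powers gives $\|u_N-v_{N,N}\|_{L^4_{[0,T]}}\les N^{-1/8}$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{THM:1}]
Let $u,v$ be two solutions with $u(0)=v(0)$, and set $w=u-v$. Their Fourier coefficients are continuous, and the argument can be restarted at any time. So it suffices to show that $w=0$ on some interval $I=[0,T']$.

By \eqref{diff}, $F(u)-F(v)=V_1w+V_2\overline w$, where $V_1,V_2$ are quadratic in $u,v$ and their conjugates. Lemma \ref{LEM:L4} gives $u,v\in L^4_{[0,T]}$, and their parts of frequency $>N$ have norm $O(N^{-\delta})$. H\"older's inequality then yields
\begin{equation}\label{prod2}
\|P_N(F(u)-F(v))\|_{L^{4/3}_{[0,T]}}+\sum_{j=1}^2\|P_NV_j\|_{L^2_{[0,T]}}\les N^{-\delta}.
\end{equation}
Fix $\kappa=\delta/3$. By Lemma \ref{LEM:Y}\,(iii), \eqref{S2}, and \eqref{prod2}, we have $\|w_N\|_{Y^0([0,T])}\les N^{\kappa-\delta}$. In particular, $w\in Y^0([0,T])$.

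Let $\phi$ have finitely many frequencies, and partition $\Z^2$ into squares $C$ of side length $K$. In $\int P_KV_1\,P_Cw\,\overline{P_{C'}\phi}$, each $C$ interacts with $O(1)$ squares $C'$, and conversely. The same holds for $V_2$ and $\overline w$. Hence, by H\"older's inequality, \eqref{S2}, the Cauchy--Schwarz inequality in $C$, and Lemma \ref{LEM:Y}\,(iii),
\[
\|w\|_{Y^0(I)}\les\Big(\sum_{j=1}^2\sum_KK^{2\kappa}\|P_KV_j\|_{L^2_I}\Big)\|w\|_{Y^0(I)}.
\]
By \eqref{prod2} and dominated convergence, the sum in parentheses tends to $0$ with $T'$. Therefore $w=0$ on $I$ for small $T'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR:2}]
Since $H^{1/3}(\T^2)\subset L^3(\T^2)$, it suffices to prove (ii). Testing the embedding on the kernel of $P_{\le N}$ shows that $s\ge\frac43-\frac2p=\frac43(1-\frac3{2p})$. If $p\le2$, this and $s>0$ give $s>\max(0,1-\frac3{2p})$, so Theorem \ref{THM:1} applies. If $p>2$, then $\FL^{s,p}\subset H^{3/10}$ by H\"older's inequality. We then apply Theorem \ref{THM:1} with the exponents $(\frac3{10},2)$.
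\end{proof}

\section{The three-dimensional case: short time intervals}\label{SEC:4}

\subsection{Setup}

In Sections \ref{SEC:4} and \ref{SEC:5}, we have $d=3$. We take $s=\frac12$ in the elliptic case and $\frac12<s<1$ in the hyperbolic case, which is enough for Theorem \ref{THM:3}.

Let $u\in C([0,T_0];H^s)$ be a solution, with $\|u(t)\|_{H^s}\le R$ for some $R\ge1$. Set $\eps=cR^{-3}$, where $c>0$ is a small constant depending only on $s$ and $\LL$. The set $u([0,T_0])$ is compact in $H^s$, so there is $N_*$ such that
\begin{equation}\label{tail}
\sup_{0\le t\le T_0}\|u_{>N_*}(t)\|_{H^s}\le\eps .
\end{equation}
Put $N_0=64N_*$. Implicit constants do not depend on $R,\eps,N_*$, while $C_*$ denotes constants that may depend on them. Finally, we choose $T\le\min(1,T_0)$ so small that finitely many conditions of the form $C_*T^{1/2}\le1$ hold. Our goal is the following bound.

\begin{proposition}\label{PROP:main}
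We have $\|u_{\le N_*}\|_{Y^s([0,T])}\le2R$ and $\|u_{>N_*}\|_{Y^s([0,T])}\le2\eps$.
\end{proposition}

The first inequality is immediate. Each function $e^{it\omega(n)}\ft u(t,n)$ has total variation $O(R^3T)$ on $[0,T]$, so $\|u_{\le N_*}\|_{Y^s([0,T])}\le R+C_*T$. The second is proved in Section \ref{SEC:5}.

\subsection{First gain}

When $s=\frac12$, Bernstein's inequality gives only $\|u_N\|_{L^6}\les RN^{1/2}$. We begin by improving this exponent on average in time.

\begin{lemma}\label{LEM:gain}
For all $N$, we have $\|u_N\|_{L^2_{[0,T]}L^6}\le C_*N^{1/3}$.
\end{lemma}

\begin{proof}
For $0\le t\le T$, set
\[
b_N=N^{-1}\|u_N\|_{L^\infty},\qquad c_N=N^{\frac12}\|u_N\|_{L^2},\qquad
B_N=\sup_K\ \min\big(1,\tfrac KN\big)^{\frac13}\,b_K .
\]
Extend these functions by zero to all $t\in\R$. By Bernstein's inequality, $b_N\le B_N\les R$.

We claim that
\begin{equation}\label{L1}
\|P_KF(u(t))\|_{L^1}\les\eps R\,B_K(t)\qquad\text{for }K\ge N_0.
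\end{equation}
Expand $F(u)$ into products of three dyadic pieces, of frequencies $K_1\ge K_2\ge K_3$. Only $K_1\ge K/8$ contributes, and $\sum_{K_1\ge K/8}c_{K_1}^2\les\eps^2$ by \eqref{tail}. The $L^1$-norm of such a product is at most $(K_1K_2)^{-1/2}c_{K_1}c_{K_2}K_3b_{K_3}$. Moreover,
\[
\sum_{K_3\le K_2}K_3b_{K_3}\le B_K\sum_{K_3\le K_2}K_3\max\big(1,\tfrac K{K_3}\big)^{\frac13}\les K_1^{\frac13}K_2^{\frac23}B_K .
\]
It remains to sum $(K_2/K_1)^{1/6}c_{K_1}c_{K_2}$, and Schur's test gives \eqref{L1}.

Next, let $g_K=K^{-1}\|v_{K,K}\|_{L^\infty}$, with $v_{K,K}$ as in \eqref{vNL}. Let $I$ be one of the $K$ intervals of length $T/K$. Bernstein's inequality and Lemma \ref{LEM:short}\,(ii) give
\[
\|g_K\|_{L^4(I)}\les\|v_{K,K}\|_{L^4_IL^3}\les RK^{-\frac12}.
\]
Hence $\|g_K\|_{L^4([0,T])}\les RK^{-1/4}$.

By Duhamel's formula, Lemma \ref{LEM:short}\,(i), and \eqref{L1}, for $K\ge N_0$,
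\[
b_K(t)\le g_K(t)+C\eps R\int_{t_K(t)}^tK^{-1}\min\big(K^3,|t-t'|^{-\frac32}\big)B_K(t')\,dt'.
\]
The kernel is even and decreasing in $|t-t'|$, and its integral is $O(1)$. Therefore
\begin{equation}\label{max}
b_K\le g_K+C\eps R\,\M B_K ,
\end{equation}
where $\M$ is the Hardy--Littlewood maximal operator in time.

Now fix $N$. From the definition, $\min(1,K/N)^{1/3}B_K\le B_N$ for every $K$. Multiply \eqref{max} by $\min(1,K/N)^{1/3}$ and take the supremum over $K$, using $b_K\les R$ for $K<N_0$. On $[0,T]$, this gives
\[
B_N\le C_*N^{-\frac13}+\sum_K\min\big(1,\tfrac KN\big)^{\frac13}g_K+C\eps R\,\M B_N .
\]
Take the $L^4([0,T])$-norm. Since $B_N$ is bounded and $\eps R\le c$, the maximal theorem lets us absorb the last term. We obtain $\|b_N\|_{L^4}\le\|B_N\|_{L^4}\le C_*N^{-1/4}$. The lemma follows from
\[
\|u_N\|_{L^6}\le\|u_N\|_{L^2}^{1/3}\|u_N\|_{L^\infty}^{2/3}\les R^{\frac13}N^{\frac12}b_N^{2/3}.\qedhere
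\]
\end{proof}

\subsection{Endpoint Strichartz bound}

Lemma \ref{LEM:gain} supplies the a priori finiteness needed in the next, linear, argument.

\begin{lemma}\label{LEM:end}
Let $N\ge N_0$, and let $I\subset[0,T]$ be an interval with $|I|\le N^{-1}$. Set $y_K=\|u_K\|_{L^2_IL^6}$. Then
\begin{equation}\label{end}
\sum_{K\le N}K^{2s}y_K^2\les\eps^2,\qquad\text{and}\qquad
K^sy_K\les\eps\big(\tfrac KN\big)^{\frac12}\ \text{ for }K>N.
\end{equation}
\end{lemma}

\begin{proof}
Let $K\ge N_0$. By telescoping,
\[
P_KF(u)=\sum_{L\ge K/8}P_K\big(F(u_{\le L})-F(u_{\le L/2})\big).
\]
By \eqref{diff}, and up to conjugation of the factors, each difference is a sum of three terms $u_La_1a_2$ with $a_j\in\{u_{\le L},u_{\le L/2}\}$.

\smallskip\noindent
\textbf{Case 1:} $L\le64K$. Write $a_j=u_{\le N_*}+a_j'$, so that $\|a_j'\|_{L^3}\les\eps$ by \eqref{tail} and Sobolev's inequality. The term with two low factors satisfies
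\[
\|u_Lu_{\le N_*}^2\|_{L^2}\le\|u_{\le N_*}\|_{L^6}^2\|u_L\|_{L^6}\le C_*\|u_L\|_{L^6}.
\]
The other terms are $O(\eps R\|u_L\|_{L^6})$ in $L^{6/5}$.

\smallskip\noindent
\textbf{Case 2:} $L>64K$. Write $a_j=u_{\le L/32}+a_j'$, so that $\|a_j'\|_{L^2}\les\eps L^{-1/2}$. The term $u_Lu_{\le L/32}^2$ is annihilated by $P_K$. By H\"older's inequality in $L^6\times L^2\times L^3$, the other terms are $O(\eps RL^{-1/2}\|u_L\|_{L^6})$ in $L^1$. Thus, by Bernstein's inequality,
\[
\|P_K(u_La_1a_2)\|_{L^{6/5}}\les\eps R\big(\tfrac KL\big)^{\frac12}\|u_L\|_{L^6}.
\]

\smallskip
Divide $I$ into $\max(1,K/N)$ equal intervals. On each of them, apply Lemma \ref{LEM:short}\,(ii) with $(q,r)=(2,6)$. We place the terms with two low factors from Case 1 in $L^1_tL^2_x$, which gains a factor $T^{1/2}$ over $L^2_tL^2_x$, and the others in $L^2_tL^{6/5}_x$. Summing squares, we obtain
\begin{equation}\label{lin}
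y_K\le Cf_K+\eta\sum_{L\ge K/8}\big(\tfrac KL\big)^{\frac12}y_L,\qquad \eta=C\eps R+C_*T^{\frac12},
\end{equation}
where
\[
f_K=\|u_K(t_I)\|_{L^2}\ \text{ for }N_0\le K\le N,\qquad
f_K=\eps K^{-s}\big(\tfrac KN\big)^{\frac12}\ \text{ for }K>N.
\]
For $K<N_0$, Bernstein's inequality shows that \eqref{lin} holds with $f_K=T^{1/2}K^{1/2}R$.

To solve \eqref{lin}, set $\rho(K,L)=(K/L)^{2/5}$ for $L\ge K$ and $\rho(K,L)=(L/K)^2$ for $L\le K$. The sum $\sum_L\rho(K,L)y_L$ is finite by Lemma \ref{LEM:gain}, because $\frac13<\frac25$. Since $L^{2/5}\rho(K,L)$ is nondecreasing in $L$ and $\frac25<\frac12$, we have
\[
\sum_{L\le8L'}\rho(K,L)\big(\tfrac L{L'}\big)^{\frac12}\les\rho(K,L').
\]
Multiply the inequality \eqref{lin} for $y_L$ by $\rho(K,L)$ and sum over $L$. As $\eta$ is small, the last term can be absorbed, and we find
\begin{equation}\label{solved}
y_K\le\sum_L\rho(K,L)y_L\les\sum_L\rho(K,L)f_L .
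\end{equation}
Since $\frac12\le s<1$, this implies
\[
K^sy_K\les\sum_L\min\big(\tfrac KL,\tfrac LK\big)^{\frac9{10}}L^sf_L .
\]
By \eqref{tail} and the choice of $T$, we have $\sum_{L\le N}L^{2s}f_L^2\les\eps^2$. Also, $L^sf_L=\eps(L/N)^{1/2}$ for $L>N$. Both bounds in \eqref{end} follow, the first by Schur's test.
\end{proof}

\subsection{The first time scale}

For $N\ge N_0$ and an interval $I\subset[0,T]$, set
\[
h_N=u_{\le N}-u_{\le N_*}=P_{\le N}u_{>N_*},\qquad
\NN(N,I)=\sup_\phi\Big|\int_I\int F(u)\overline\phi\,dx\,dt\Big|.
\]
The supremum is over all $\phi$ with frequencies in $Q_N$ and $\|\phi\|_{Y^{-s}(I)}\le1$. By Duhamel's formula, \eqref{tail}, and Lemma \ref{LEM:Y}\,(iii),
\begin{equation}\label{duh}
\|h_N\|_{Y^s(I)}\le\eps+C\,\NN(N,I).
\end{equation}

\begin{lemma}\label{LEM:base}
If $N\ge N_0$ and $|I|\le N^{-1}$, then $\|h_N\|_{Y^s(I)}\le2\eps$.
\end{lemma}

\begin{proof}
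Write $u=\ell+H$, with $\ell=u_{\le N}$ and $H=u_{>N}$. Let
$\|f\|_{B^s_{r,2}}^2=\sum_KK^{2s}\|f_K\|_{L^r}^2$.
From $\|f\|_{L^3}^2\le\|f\|_{L^2}\|f\|_{L^6}$ and the Cauchy--Schwarz inequality, we have
\[
\|\ell(t)\|_{B^s_{3,2}}^4\les R^2\sum_{K\le N}K^{2s}\|u_K(t)\|_{L^6}^2 .
\]
Therefore \eqref{end} and the embedding $B^{1/2}_{3,2}\subset L^6$ give
\[
\|\ell\|_{L^4_IL^6}\les\|\ell\|_{L^4_IB^s_{3,2}}\les(R\eps)^{\frac12}.
\]
By the same interpolation, \eqref{tail}, and \eqref{end},
\[
\|H\|_{L^4_IL^3}\les\sum_{K>N}\eps K^{-s}\big(\tfrac KN\big)^{\frac14}\les\eps N^{-s}.
\]

Let $\phi$ be as in the definition of $\NN(N,I)$. The pair $(4,3)$ is admissible. So Lemmas \ref{LEM:short}\,(ii) and \ref{LEM:Y}\,(ii), together with Minkowski's and Bernstein's inequalities, give
\[
\|\phi\|_{L^4_IB^{-s}_{3,2}}\les1,\qquad\|\phi\|_{L^4_IL^3}\les N^s,\qquad\|\phi\|_{L^4_IL^\infty}\les N^{s+1}.
\]
Telescoping as in the previous proof, we have
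$\|P_KF(\ell)\|_{L^{3/2}}\les\|\ell\|_{L^6}^2\sum_{L\ge K/8}\|P_L\ell\|_{L^3}$.
Hence $\|F(\ell)\|_{B^s_{3/2,2}}\les\|\ell\|_{L^6}^2\|\ell\|_{B^s_{3,2}}$, and $F(\ell)$ contributes $O((R\eps)^{3/2})$ to $\NN(N,I)$.

Since $|F(u)-F(\ell)|\les|\ell|^2|H|+|H|^3$, the rest contributes at most a constant times
\[
\|\ell\|_{L^4_IL^6}^2\|H\|_{L^4_IL^3}\|\phi\|_{L^4_IL^3}+\|H\|_{L^4_IL^3}^3\|\phi\|_{L^4_IL^\infty}
\les R\eps^2+\eps^3N^{1-2s}.
\]
Thus $\NN(N,I)\les(R\eps)^{3/2}=c^{1/2}\eps$, and the lemma follows from \eqref{duh}.
\end{proof}

\section{Induction on the time scale}\label{SEC:5}

In the hyperbolic case, we fix $\kappa=\frac14(s-\frac12)$ in \eqref{S3h}.

\subsection{Multilinear estimates}

The next lemma is of a standard type; compare \cite{B93,KV}. We include its proof.

\begin{lemma}\label{LEM:tri}
Let $I\subset[0,1]$.

\smallskip\noindent\textup{(i)} In the hyperbolic case, if $g$ has frequencies in $Q_K$, then
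\begin{equation}\label{bil}
\|vg\|_{L^2_I}\les K^{\frac12+2\kappa}\|v\|_{Y^0(I)}\|g\|_{Y^0(I)}.
\end{equation}

\noindent\textup{(ii)} In both cases, if $\phi$ has finitely many frequencies, then
\begin{equation}\label{tri}
\Big|\int_I\int v_1v_2v_3\overline\phi\,dx\,dt\Big|\les\|\phi\|_{Y^{-s}(I)}\prod_{j=1}^3\|v_j\|_{Y^s(I)}.
\end{equation}
Any of the factors in the integral may be conjugated.
\end{lemma}

\begin{proof}
For (i), partition $\Z^3$ into cubes $C$ of side length $K$. The products $(P_Cv)g$ are almost orthogonal in $L^2$, and we apply \eqref{S3h} to both factors.

For (ii), decompose the four functions dyadically, and order the frequencies as $N_1\ge N_2\ge N_3\ge N_4$. Only $N_1\sim N_2$ contributes.

In the elliptic case, decompose the two highest pieces into cubes of side length $N_3$. Each cube of one interacts with $O(1)$ cubes of the other. We apply H\"older's inequality with the exponents $(\frac72,\frac72,\frac72,7)$, then \eqref{S3}, and then the Cauchy--Schwarz inequality over the cubes. This bounds the integral by the product of the four $Y^0$-norms times
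\[
N_3^{\frac3{14}}N_4^{\frac{11}{14}}=(N_3N_4)^s\gamma,\qquad \gamma=(N_4/N_3)^{\frac27}.
\]
In the hyperbolic case, pair $N_1$ with $N_3$ and $N_2$ with $N_4$, and use \eqref{bil}. This gives the same bound with $\gamma=(N_3N_4)^{-2\kappa}$.

If $\phi$ carries $N_1$ or $N_2$, the dyadic term is therefore bounded by $\gamma$ times the product of the norms of the four pieces, taken in $Y^s$ and $Y^{-s}$. If $\phi$ carries $N_j$ with $j\ge3$, there is an additional factor $(N_j/N_1)^{2s}\le1$. We sum over $N_1\sim N_2$ by the Cauchy--Schwarz inequality, and over $N_3\ge N_4$ by Schur's test.
\end{proof}

Since $u_{\le N_*}$ is bounded by $C_*$ in $C^1_x$, we also have
\begin{equation}\label{low}
\Big|\int_I\int u_{\le N_*}^2\,g\,\overline\phi\,dx\,dt\Big|\le C_*T\|g\|_{L^\infty_IH^s}\|\phi\|_{Y^{-s}(I)}
\end{equation}
for $I\subset[0,T]$, again with arbitrary conjugations.

\subsection{Doubling the intervals}

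\begin{proof}[Proof of Proposition \ref{PROP:main}]
For dyadic $\lambda\ge1$, consider the statement
\begin{equation}\label{ind}
\|h_N\|_{Y^s(I)}\le2\eps\quad\text{for all $N\ge N_0$ and all intervals $I\subset[0,T]$ with $|I|\le\lambda/N$}.
\end{equation}
It holds for $\lambda=1$ by Lemma \ref{LEM:base}. If it holds for every $\lambda$, we may take $I=[0,T]$ for every $N$, and the proposition follows from Fatou's lemma as $N\to\infty$. So we assume \eqref{ind}, fix $N\ge N_0$ and $I$ with $|I|\le2\lambda/N$, and estimate $\NN(N,I)$. None of the constants below depends on $\lambda$.

For $K>N$, divide $I$ into $2K/N$ equal intervals $J$. Since $|J|\le\lambda/K$ and $u_K=h_K-h_{K/2}$, the hypothesis \eqref{ind} gives
\begin{equation}\label{pieces}
\|u_K\|_{Y^0(J)}\les\eps K^{-s}.
\end{equation}
Similarly, dividing $I$ into $16$ intervals and using Lemma \ref{LEM:Y}\,(i), we get
\[
\|h_N\|_{Y^s(I)}+\|h_{8N}\|_{Y^s(I)}\les\eps .
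\]
Let $\ell=u_{\le N}=u_{\le N_*}+h_N$ and $H=u_{>N}$. Then $\|\ell\|_{Y^s(I)}\les R$, and
\[
F(u)=F(\ell)\pm\big(2|\ell|^2H+\ell^2\overline H\big)+E,\qquad|E|\les|\ell||H|^2+|H|^3 .
\]
Let $\phi$ be as in the definition of $\NN(N,I)$.

\smallskip\noindent
\textbf{Step 1: terms of degree at most one in $H$.}
Both $\ell$ and $\phi$ have frequencies in $Q_N$. So, after pairing with $\phi$, we may replace $H$ by $h_{8N}-h_N$ in these terms. They then become sums of products of three factors taken from $u_{\le N_*}$, $h_N$, and $h_{8N}$. If at least two of the factors are $u_{\le N_*}$, we use \eqref{low}. Otherwise we use \eqref{tri}. The total contribution is at most $C_*T+CR\eps^2$.

\smallskip\noindent
\textbf{Step 2: the term $E$ in the elliptic case.}
Here $s=\frac12$. Apply \eqref{S3} with $p=\frac{15}4$ on each interval $J$, and use \eqref{pieces}. Since $\frac4{15}<\frac13$,
\[
\|H\|_{L_I^{15/4}}\les\sum_{K>N}\big(\tfrac KN\big)^{\frac4{15}}\eps K^{-\frac13}\les\eps N^{-\frac13}.
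\]
By \eqref{S3} and the Littlewood--Paley inequality,
\[
\|\ell\|_{L^5_I}\les\|\ell\|_{Y^{1/2}(I)}\les R,\qquad
\|\phi\|_{L_I^{15/4}}\les N^{\frac23},\qquad\|\phi\|_{L^5_I}\les N.
\]
As $\frac15+3\cdot\frac4{15}=1$, H\"older's inequality gives
\[
\int_I\int|E\phi|\les\|\ell\|_{L^5_I}\|H\|_{L_I^{15/4}}^2\|\phi\|_{L_I^{15/4}}+\|H\|_{L_I^{15/4}}^3\|\phi\|_{L^5_I}\les R\eps^2 .
\]

\smallskip\noindent
\textbf{Step 3: the term $E$ in the hyperbolic case.}
Here $s=\frac12+4\kappa$. By \eqref{pieces}, Lemma \ref{LEM:Y}\,(i), and \eqref{S3h},
\begin{align*}
\|H\|_{Y^0(I)}&\les\sum_{K>N}\big(\tfrac KN\big)^{\frac12}\eps K^{-s}\les\eps N^{-s},\\
\|H\|_{L^4_I}&\les\sum_{K>N}\big(\tfrac KN\big)^{\frac14}\eps K^{\frac14+\kappa-s}\les\eps N^{\frac14+\kappa-s}.
\end{align*}
Applying \eqref{bil} to the dyadic pieces of $\ell$, and to $\phi$, we get
$\|\ell H\|_{L^2_I}\les R\eps N^{-s}$ and $\|\phi H\|_{L^2_I}\les\eps N^{1/2+2\kappa}$.
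Also $\|\phi\|_{L^4_I}\les N^{1/4+\kappa+s}$. Hence
\[
\int_I\int|E\phi|\les\|\ell H\|_{L^2_I}\|\phi H\|_{L^2_I}+\|H\|_{L^4_I}^3\|\phi\|_{L^4_I}
\les R\eps^2N^{-2\kappa}+\eps^3N^{-4\kappa}.
\]

\smallskip
In both cases, $\NN(N,I)\le C_*T+CR\eps^2$. By \eqref{duh} and the choice of $\eps$ and $T$, we conclude that $\|h_N\|_{Y^s(I)}\le2\eps$. This is \eqref{ind} with $2\lambda$ in place of $\lambda$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{THM:3}]
Let $u,v\in C([0,T_0];H^s)$ be solutions with $u(0)=v(0)$. Choose $R,\eps,N_*,T$ as in Section \ref{SEC:4}, for both solutions at once. By Proposition \ref{PROP:main}, $w=u-v$ belongs to $Y^s([0,T])$.

By \eqref{diff}, $F(u)-F(v)$ is a sum of products of $w$ or $\overline w$ with two factors taken from $u$, $v$, and their conjugates. Split these two factors at frequency $N_*$. When both are low, we use \eqref{low}, which holds equally with $v_{\le N_*}$. Otherwise we use \eqref{tri} and Proposition \ref{PROP:main}. Lemma \ref{LEM:Y}\,(iii), applied to all finite sets $E$, then gives
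\[
\|w\|_{Y^s([0,T])}\le(C_*T+CR\eps)\|w\|_{Y^s([0,T])}\le\tfrac12\|w\|_{Y^s([0,T])}.
\]
Thus $w=0$ on $[0,T]$. Since $T$ depends only on $R,\eps,N_*$, finitely many repetitions give $w=0$ on $[0,T_0]$.
\end{proof}

\appendix

\section{Proof of Theorem \ref{THM:4}}\label{SEC:A}

Let $u,v\in C([0,T_0];H^{1/2}(\R^3))$ be solutions with $u(0)=v(0)$. Choose $R,\eps,N_*,T$ as in Section \ref{SEC:4}, with $s=\frac12$, and set $I=[0,T]$.

On $\R^3$, Lemma \ref{LEM:short} holds with no restriction on $|t|$ or $|I|$. The proofs of Lemma \ref{LEM:gain} and of \eqref{solved} use only that lemma, the maximal theorem, and the inequalities of H\"older, Sobolev, and Bernstein. They therefore remain valid. In deriving \eqref{lin} we no longer need to divide $I$, so we may take $f_K=\|u_K(0)\|_{L^2}$ for all $K\ge N_0$. Then $f_K\le C_*K^{-1/2}$ for all $K$, and \eqref{solved} gives
\[
\|u_K\|_{L^2_IL^6}\le C_*K^{-\frac12}.
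\]
Hence $u\in L^2_IL^6$, and likewise $v\in L^2_IL^6$.

Let $w=u-v$. In \eqref{diff}, split the two factors other than $w$ at frequency $N_*$. The terms with two low factors are bounded in $L^1_IL^2$ by $C_*T^{1/2}\|w\|_{L^2_IL^6}$. The other terms are bounded in $L^2_IL^{6/5}$ by $C\eps R\|w\|_{L^2_IL^6}$. The endpoint Strichartz estimate \cite{KT} gives $\|w\|_{L^2_IL^6}\le\frac12\|w\|_{L^2_IL^6}$. Thus $w=0$ on $I$, and by repetition on $[0,T_0]$. \qed

\end{document}
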